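\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
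\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\title{On the hydrodynamic limit of non-gradient quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a hydrodynamic limit, under diffusive scaling and at low energy, for the Schr\"odinger dynamics of finite range frustration-free Hamiltonians whose local ground states are the permutation symmetric states, and of their weak perturbations. There is no mean-field parameter and no noise, and we assume neither a continuous symmetry nor ergodicity. The limit is a quasilinear Schr\"odinger map equation whose coefficients solve a many-body cell problem. For the Rokhsar--Kivelson Hamiltonian of a non-gradient exclusion process reversible under Bernoulli measures, it is an Euler--Korteweg system governed by the Green--Kubo diffusion matrix. We also prove that the mean-field equation is in general not the limit, and that our hypothesis on the initial energy cannot be dropped.
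\end{abstract}

\section{Introduction}

We study the limit $N\to\infty$ of the many-body Schr\"odinger equation
\begin{equation}\label{eq:schro}
i\partial_t\omega_N=[H_N(t),\omega_N],\qquad
H_N(t)=\sum_{x\in(\Z/N\Z)^d}\tau_x\big(N^2h+Nw+v\big)\big(t,\tfrac xN\big),
\end{equation}
for $0\le t\le T$. Each cell $x$ consists of $k$ sites $(x,1),\dots,(x,k)$, each site carries a copy of $\C^n$, $\omega_N(t)$ is a density matrix, and $\tau_x$ is the translation by $x$. The coefficients $h,w,v$ are smooth functions on $[0,T]\times\T^d$, where $\T^d=\R^d/\Z^d$. Their values are self-adjoint operators acting on the cells of a cube $Q\supseteq\{0,1\}^d$. The integers $d,k\ge1$, $n\geq2$ and the cube $Q$ are arbitrary but fixed. The factor $N^2$ is the diffusive change of time: in microscopic units, $w$ and $v$ are perturbations of sizes $N^{-1}$ and $N^{-2}$ of the interaction $h$.

For a finite $\Lambda\subset\Z^d$, let $\Pi_\Lambda$ be the orthogonal projection onto the vectors which are invariant under all permutations of the sites of $\Lambda$. Let $\cB_0$ consist of the bonds $\{(0,1),(\be_j,1)\}$, $1\le j\le d$, and $\{(0,l),(0,l+1)\}$, $1\le l<k$. We write $P_b$ for the exchange of the two ends of a bond $b$, and set $h^0:=\sum_{b\in\cB_0}(1-P_b)$. Our only assumptions are that, for some $c_0>0$,
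\begin{equation}\label{eq:hyp}
h\,\Pi_Q=0,\qquad h\ge c_0h^0,\qquad \Pi_Q\,w\,\Pi_Q=0 .
\end{equation}
The first two say that the leading part of $H_N$ is frustration-free and that its ground states are the symmetric vectors.\footnote{If $h\ge0$ does not depend on $x$, it is enough that the lower bound hold for a finite sum of translates of $h$, since averaging these translates does not change $H_N$.} The operator $h$ need not commute with any one-parameter subgroup of $SU(n)$.

\medskip

Let $\fh$ be the space of Hermitian $n\times n$ matrices, with scalar product $X\cdot Y=\tr XY$, and let $M\subset\fh$ be the manifold of rank one projections, that is $\C P^{n-1}$. For a local operator $B$ and $p\in M$, we denote by $\la B\ra_p$ the expectation of $B$ in the state where every site is in the state $p$. By polarization, the last condition in \eqref{eq:hyp} means that $\la w\ra_p=0$ for all $p$. For $X\in\fh$, $X^{(y)}$ is the sum of the copies of $X$ acting on the $k$ sites of the cell $y$.

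Given $p\in M$ and $z=(z_1,\dots,z_d)\in(T_pM)^d$, choose $X_j\in\fh$ with $z_j=i[X_j,p]$. The effective energy density is
\begin{equation}\label{eq:cell}
e(t,x,p,z):=\inf_K\Big\la\tfrac12[Z,[h,Z]]+i[w,Z]+v\Big\ra_p,\qquad
Z=\sum_{y\in\Z^d}\Big(\sum_{j=1}^dy_jX_j^{(y)}+\tau_yK\Big).
\end{equation}
Here $h,w,v$ are evaluated at $(t,x)$, $K$ ranges over all self-adjoint local operators, and only finitely many terms of $Z$ contribute to the commutators. We will see that $e$ is smooth, does not depend on the choice of the $X_j$, and is a uniformly convex polynomial of degree two in $z$. The limit equation, for $u:[0,T]\times\T^d\to M$, is
\begin{equation}\label{eq:limit}
ik\,\partial_tu=\Big[\frac{\delta E}{\delta u},u\Big],\qquad
E(t,u):=\int_{\T^d}e(t,x,u,\nabla u)\,dx .
\end{equation}
The variational derivative may be computed with any smooth extension of $e$ to $\fh\times\fh^d$, because vectors normal to $M$ at $u$ commute with $u$.

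We write $\la B\ra_{N,t}=\tr(\omega_N(t)B)$, and we compare $\omega_N$ with a map $u$ through
$$
E_N(t):=\frac1{N^d}\la H_N(t)\ra_{N,t},\qquad
\delta_N(t):=1-\frac1{kN^d}\sum_x\big\la u(t,\tfrac xN)^{(x)}\big\ra_{N,t}.
$$
Thus $\delta_N(t)$ is the expected fraction of sites which are not in the state prescribed by $u$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp}, and let $u\in\mathcal C^4([0,T]\times\T^d,M)$ solve \eqref{eq:limit}. There is a constant $C$, depending only on $u$, $T$ and the model, such that for any solutions $\omega_N$ of \eqref{eq:schro},
\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\ \sup_{t\in[0,T]}\delta_N(t)\ \le\ C\limsup_{N\to\infty}\Big(\delta_N(0)^{1/2}+\big(E_N(0)-E(0,u(0))\big)_+\Big).
\end{equation}
If the right-hand side is zero, then uniformly in $t\in[0,T]$ we have $E_N(t)\to E(t,u(t))$ and, for every local operator $B$,
\begin{equation}\label{eq:local}
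\frac1{N^d}\sum_x\big|\la\tau_xB\ra_{N,t}-\la B\ra_{u(t,x/N)}\big|\longrightarrow0 .
\end{equation}
\end{thm}

We call the initial data \emph{well-prepared} when the right-hand side of \eqref{eq:main} is zero.

\begin{rem}\label{rem:data}
i) Well-prepared pure states exist for every initial profile (Proposition \ref{prop:prepared}). If $k=1$, $h(0,\cdot)=h^0$ and $w(0,\cdot)=0$, the product states $\bigotimes_xu(0,x/N)$ are well-prepared, and any other interaction satisfying \eqref{eq:hyp} may then be switched on in macroscopic time.

ii) Suppose that $n=2$, that $h,w,v$ are constant, and that $u(0)$ is smooth and omits a point of $M\simeq S^2$. In a Darboux coordinate, and after modifying $e$ away from the range of $u(0)$, \eqref{eq:limit} is one of the quasilinear Hamiltonian Schr\"odinger equations for which Feola and Iandoli \cite{FI} prove local well-posedness in $H^s(\T^d)$, $s>2d+11$. Their ellipticity hypothesis follows from the uniform convexity of $e$.
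\end{rem}

Our main example is a gas of hard-core bosons with correlated hopping. Take $n=2$, $k=1$, $w=0$, and denote by $\eta_y\in\{0,1\}$ the occupation numbers. Let $v$ be a real local function of $\eta$, and let
\begin{equation}\label{eq:gas}
h=\sum_{j=1}^dc_j(\eta)\,\big(1-P_{\{0,\be_j\}}\big),
\end{equation}
where $c_j>0$ is a local function which does not depend on $\eta_0,\eta_{\be_j}$. Then $-\sum_x\tau_xh$ is the generator of an exclusion process with speed change, and \eqref{eq:schro} runs it in real rather than imaginary time. Write $\mathbb E_\rho$ for the Bernoulli expectation of density $\rho$, $\chi=\rho(1-\rho)$, and $\nabla_j$ for the increment under the exchange of $\eta_0$ and $\eta_{\be_j}$. The Green--Kubo diffusion matrix of the process is given, for $a\in\R^d$, by (see \cite{FUY,KL})
\begin{equation}\label{eq:GK}
a\cdot D(\rho)a=\frac1{2\chi}\inf_{f\text{ local}}\ \sum_{j=1}^d\mathbb E_\rho\Big[c_j\,\Big|\nabla_j\sum_y\big((a\cdot y)\eta_y+\tau_yf\big)\Big|^2\Big].
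\end{equation}
Let $p(\rho,\theta)$ be the projection onto $\sqrt{1-\rho}\,|0\ra+\sqrt\rho\,\exp(i\theta)|1\ra$. We check in Appendix \ref{sect:examples} that for $u=p(\rho,\theta)$ with $0<\rho<1$,
\begin{equation}\label{eq:gasenergy}
E=\int_{\T^d}\Big(\chi\,\nabla\theta\cdot D(\rho)\nabla\theta+\frac{\nabla\rho\cdot D(\rho)\nabla\rho}{4\chi}+\mathbb E_\rho[v]\Big)dx,
\end{equation}
and that \eqref{eq:limit} is the system of Euler--Korteweg type
\begin{equation}\label{eq:EK}
\partial_t\rho+2\dv\big(\chi D(\rho)\nabla\theta\big)=0,\qquad \partial_t\theta+\frac{\delta E}{\delta\rho}=0 .
\end{equation}
The mean-field (Gutzwiller) approximation uses product states only. It leads to the same system with $D$ replaced by $D^0=\mathrm{diag}(\mathbb E_\rho[c_j])$, which corresponds to $f=0$ in \eqref{eq:GK}. The two matrices differ in general. For instance, $D<D^0$ on $(0,1)$ if $d=1$ and $c_1=1+\eta_{-1}\eta_2$.

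Our second result shows that neither the infimum in \eqref{eq:cell} nor the energy term in \eqref{eq:main} is an artefact of the proof.

\begin{thm}\label{thm:sharp}
Consider the lattice gas \eqref{eq:gas}.

i) Let $u=p(\rho,\theta)$ be any $\mathcal C^1$ map with $0<\rho<1$. Suppose that some solutions of \eqref{eq:schro} satisfy $\sup_NE_N(0)<\infty$ and $\delta_N(t)\to0$ for every $t$. Then the first equation of \eqref{eq:EK} holds. Hence a solution of the mean-field system for which $\dv(\chi(D^0-D)\nabla\theta)\not\equiv0$ is not such a limit, even when the initial data are product states.

ii) Let $v=0$, $\rho_0\in(0,1)$ and $\beta>0$. There are solutions of \eqref{eq:schro} such that $E_N\to\beta$ and $\sup_t\delta_N(t)\to0$, where $\delta_N$ is computed with the map
$$
u^*(t,x)=p\Big(\rho_0,\,-\beta t\,\frac{D_{11}'(\rho_0)}{D_{11}(\rho_0)}\Big).
$$
The constant $u^*(0,\cdot)$ is a stationary solution of \eqref{eq:limit}, and $u^*$ is not a solution if $D_{11}'(\rho_0)\ne0$.
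\end{thm}

\subsection{A second example: anisotropy from quantum fluctuations}

The term $w$ has zero mean in every uniform product state, but it produces a potential through \eqref{eq:cell}. Consider the Heisenberg-compass ferromagnet of spin $1/2$ on $\Z^3$:
$$
h=h^0,\qquad w=\kappa\sum_{j=1}^3\big(\sigma^j_0\sigma^j_{\be_j}-\tfrac13\big),\qquad v=0,
$$
where the $\sigma^j$ are the Pauli matrices and $\kappa\in\R$. Here the cell problem can be solved (Appendix \ref{sect:examples}). With $u=\frac12(1+m\cdot\sigma)$, equation \eqref{eq:limit} becomes the Landau--Lifshitz equation with cubic anisotropy
\begin{equation}\label{eq:compass}
\partial_tm=m\times\Big(\Delta m+\frac{4\kappa^2\gamma}{1-\gamma}\,(m_1^3,m_2^3,m_3^3)\Big),
\end{equation}
where $\gamma=G(0)+G(2\be_1)-2G(\be_1+\be_2)\simeq0.185$ and $G$ is the Green function of the graph Laplacian of $\Z^3$. The mean-field equation has no anisotropy term.

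\subsection{Comments on earlier work}

It is a long-standing problem to derive a nonlinear macroscopic equation from the dynamics of a closed quantum system whose interaction is kept fixed. In 2003, Nachtergaele and Yau \cite{NY} obtained the Euler equations for interacting fermions under hypotheses which include a form of ergodicity of the infinite dynamics. The state of the question for integrable systems is discussed in \cite{DGMSV}.

For quantum spins, Landau--Lifshitz equations were derived by Moser, Prets and Spitzer \cite{MPS} in 1999 in a mean-field limit, and by Fr\"ohlich, Knowles and Lenzmann \cite{FKL} in 2007 in the mean-field and large spin limits. In these regimes the classical energy is the expectation in product states, and no cell problem arises. At fixed spin and range, Kwa\'snicki, Napi\'orkowski, Petrat and Pietruszka \cite{KNPP} justified in 2026 the free evolution of two-magnon wave packets in the Heisenberg chain. Note that if $h$ commutes with $SU(n)$ and $w=0$, as in that model, then the number of magnons is conserved and \eqref{eq:cell} reduces to a finite-dimensional problem. Our subject is the general case, in which \eqref{eq:cell} couples all magnon numbers. We know of no earlier derivation of a nonlinear macroscopic equation in that case.

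Hamiltonians built from Markov generators are named after Rokhsar and Kivelson \cite{RK}, and Henley \cite{He} explained how their low-lying spectrum reflects classical relaxation. In 2025, McRoberts, Oganesyan and Scardicchio \cite{MOS} developed a spin wave expansion and an imaginary time effective field theory for Hamiltonians of the form \eqref{eq:gas}. They found, perturbatively and numerically, that magnon interactions change the dispersion relation for four-site rates. Linear modes attached to a degeneracy which does not come from a symmetry are studied by Ren, Wang and Fang \cite{RWF}. The generation of cubic anisotropy by quantum fluctuations goes back to Van Vleck \cite{VV}; see Rau, McClarty and Moessner \cite{RMM} for the compass model, treated by expansion in the inverse spin.

On the stochastic side, non-gradient hydrodynamic limits originate in the works of Varadhan \cite{Va} and Quastel \cite{Qu}. The process associated with \eqref{eq:gas} was treated by Funaki, Uchiyama and Yau \cite{FUY} in 1996, and quantitatively by Funaki, Gu and Wang \cite{FGW} in 2024. The smoothness of $D$ is due to Bernardin \cite{Be}. The proofs of these hydrodynamic limits use the dissipation of the Markov semigroup, which \eqref{eq:schro} does not have.

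Theorem \ref{thm:main} is a zero temperature result: the microscopic energy per site is $O(N^{-2})$. It gives no rate of convergence. It also uses the invariance of the ground space under $SU(n)$, and so it does not cover Rokhsar--Kivelson Hamiltonians of interacting Gibbs measures or of dimers.

\subsection{Ideas of the proofs and outline}

The time derivative of a slowly varying sum of one-site observables contains two singular terms. One is $N$ times a current, which is not a discrete gradient. The other is $N^2$ times the commutator of $h$ with a generator of $SU(n)$. It is as large as the energy, and it is not a divergence. Both must be expressed through the macroscopic field.

At order one, the energy bound and the quantum de Finetti theorem describe the state by a Young measure on $M$. To see the order $1/N$, we take the limit of $N\la B\ra$ for local operators $B$ which annihilate symmetric vectors. These operators form a left ideal. As a result the limit is represented, above each $p\in M$, by a wave function $F$ for finitely many magnons, which has finite energy per unit volume. Averaging \eqref{eq:schro} in time shows that $F$ solves the Euler--Lagrange equation of \eqref{eq:cell}. This replaces ergodicity. At order $1/N^2$ the function $F$ does not account for everything, but the remainder is a positive functional, and so it is controlled by the missing energy. A Gronwall argument then shows that no energy goes missing.

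Several of these steps adapt known ideas. Lemmas \ref{lem:slope} and \ref{lem:dense} are a version, with a fixed number of magnons, of Varadhan's theorem on closed forms \cite{Va,KL}, and $F$ plays the role of the corrector in two-scale convergence \cite{Al}. The last step is the relative energy method of Dafermos \cite{Da}, with a defect measure as in \cite{BDS}; see \cite{GLT} for Korteweg fluids. As in the stability estimate of Jerrard and Smets \cite{JS} for the binormal flow, we write the discrepancy as the energy minus a linear functional built from the smooth solution. The example in Theorem \ref{thm:sharp} ii) parallels their use of small helices to produce a finite drift.

\medskip

Section \ref{sect:cell} is devoted to the cell problem. In Section \ref{sect:replace} we prove the replacement formula, and in Section \ref{sect:weak} we deduce a weak form of \eqref{eq:limit}. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Sections \ref{sect:th1} and \ref{sect:th2}. The appendices contain the construction of well-prepared data and the computations for the two examples.

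\section{Magnon wave functions and the cell problem}\label{sect:cell}

Let $\fA$ be the algebra of local operators on the infinite lattice, and $\fA_\Lambda$ the subalgebra of those acting on the cells of a cube $\Lambda$. Set
$$
\fL:=\{B\in\fA:\ B\,\Pi_\Lambda=0\text{ for some }\Lambda\},\qquad \fQ:=\fL\cap\fL^*.
$$
Then $\fL$ is a left ideal. Since tensor powers span the symmetric vectors, $B\in\fL\cap\fA_\Lambda$ implies $B\,\Pi_\Lambda=0$. Comparing kernels in finite dimension, we also have
\begin{equation}\label{eq:gap}
1-\Pi_\Lambda\le C_\Lambda\sum_{y\in\Lambda}\tau_yh^0 .
\end{equation}

Let $|0\ra,\dots,|n-1\ra$ be the standard basis of $\C^n$. A \emph{configuration} is a finitely supported map $\eta$ from the sites to $\{0,\dots,n-1\}$. A site where $\eta$ equals $\alpha\neq0$ carries a \emph{magnon} of colour $\alpha$. The algebra $\fA$ acts in the natural way on all complex functions of $\eta$, and in particular on the space $\ell^2$ of square summable ones. We denote by $\Omega$ the indicator of the empty configuration, and by $U_y$ the translations, so that $\tau_yB=U_yBU_{-y}$. The pairing $\la f,F\ra=\sum_\eta\overline{f(\eta)}F(\eta)$ is used on $\ell^2$, and also for arbitrary $F$ when $f$ is finitely supported. Testing on finitely supported functions, one sees that
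\begin{equation}\label{eq:cluster}
\tau_aB\longrightarrow\la\Omega,B\Omega\ra\,\mathrm{Id}\quad\text{weakly on }\ell^2\text{ as }|a|\to\infty .
\end{equation}

A \emph{sector} is the set of configurations with a given number of magnons of each colour. A function is \emph{symmetric} if it is constant on each sector, or equivalently if it is annihilated by $\fL$. Let $\cD$ be the space of finitely supported functions whose sum on each sector is zero. Then $\cD=\fL^*\Omega$. Indeed $\fL^*\Omega$ is orthogonal to symmetric functions. Conversely, if the configurations in the support of $f\in\cD$ lie in $\Lambda$, then $|\Omega\ra\la f|$, viewed as an element of $\fA_\Lambda$, belongs to $\fL$.

\begin{defi}
$\cK$ is the space of functions $F$, modulo symmetric functions, such that $BF\in\ell^2$ for all $B\in\fL$ and $U_yF-F$ is symmetric for all $y\in\Z^d$. For $B\in\fQ\cap\fA_\Lambda$ and $F,F'\in\cK$, we set
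$$
B[F,F']:=\la(1-\Pi_\Lambda)F,BF'\ra,\qquad B[F]:=B[F,F].
$$
\end{defi}

The quantity $B[F]$ does not depend on $\Lambda$, is unchanged when $B$ is translated, and is nonnegative when $B\ge0$. We equip $\cK$ with the norm
$$
\|F\|^2:=h^0[F]=\frac12\sum_{b\in\cB_0}\sum_\eta|F(\eta^b)-F(\eta)|^2,
$$
where $\eta^b$ is obtained from $\eta$ by the exchange along $b$. By \eqref{eq:gap}, each $B\in\fL$ is bounded from $\cK$ to $\ell^2$. A Cauchy sequence, normalized to vanish at one point of each sector, converges pointwise, and it follows that $\cK$ is a Hilbert space.

For $\zeta\in(\C^{n-1})^d$, let $\ell_\zeta\in\cK$ be the function equal to $\sum_jy_j\zeta_j(\alpha)$ on the configurations made of a single magnon of colour $\alpha$ in the cell $y$, and to zero on all others. For $f$ finitely supported and vanishing on the empty configuration, let $\Gamma_f:=\sum_yU_yf\in\cK$. We first state the five lemmas that we need; their proofs follow.

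\begin{lem}\label{lem:module}
Let $\xi:\fL\to\ell^2$ be linear, with $\xi(AB)=A\,\xi(B)$ and $\xi(\tau_yB)=U_y\xi(B)$ for all $A\in\fA$, $B\in\fL$, $y\in\Z^d$. There is a unique $F\in\cK$ such that $\xi(B)=BF$ for all $B\in\fL$.
\end{lem}

\begin{lem}\label{lem:slope}
For $F\in\cK$ there is a unique $\zeta$, called the slope of $F$, such that $F-\ell_\zeta$ is translation invariant. Moreover $|\zeta|\le\|F\|$.
\end{lem}

\begin{lem}\label{lem:dense}
The functions $\Gamma_f$, $f\in\cD$, are dense in the space $\cK_0$ of elements of $\cK$ with slope zero.
\end{lem}

A \emph{frame} at $p\in M$ is a matrix $g\in U(n)$ such that $p=g|0\ra\la0|g^*$. We write $B^g$ for the conjugate of $B\in\fA$ by $g$ at every site, with the convention $X^g=g^*Xg$ on one site. This operation preserves $\fL$, $\fQ$ and $h^0$, and $\la B\ra_p=\la\Omega,B^g\Omega\ra$. The formula $z_j^g=|\zeta_j\ra\la0|+|0\ra\la\zeta_j|$ identifies $z\in(T_pM)^d$ with a slope $\zeta$, where $\C^{n-1}\simeq|0\ra^\perp$.

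A triple $\bB=(B_2,B_1,B_0)$ of self-adjoint elements of some $\fA_\Lambda$ is \emph{admissible} if $B_2\in\fQ$ and $\Pi_\Lambda B_1\Pi_\Lambda=0$. In that case $B_1^g\Omega\in\cD$, and we define
$$
J^g(\bB;F):=B_2^g[F]+2\re\la B_1^g\Omega,F\ra+\la B_0\ra_p,\qquad F\in\cK .
$$
The triples $\bH:=(h,w,v)$ and $\partial_t\bH$ are admissible at each $(t,x)$.

\begin{lem}\label{lem:cell}
Let $g$ be a frame at $p$ and $\zeta$ the slope corresponding to $z$. Then $e(t,x,p,z)$ is the minimum of $J^g(\bH(t,x);F)$ over the $F\in\cK$ of slope $\zeta$. The minimizer is unique, and among functions of slope $\zeta$ it is characterized by
\begin{equation}\label{eq:EL}
\sum_y\la U_yf,\ h^gF+w^g\Omega\ra=0\qquad\forall f\in\cD .
\end{equation}
Moreover $e$ extends to a smooth function on $[0,T]\times\T^d\times\fh\times\fh^d$ which is a polynomial of degree two in $z$, with quadratic part at least $c|z|^2$ for some $c>0$.
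\end{lem}

The sum in \eqref{eq:EL} is finite, because
\begin{equation}\label{eq:support}
h^gF+w^g\Omega\ \text{ vanishes on the configurations with no magnon in }Q .
\end{equation}
From now on we fix such an extension of $e$. Given $Y\in\mathcal C^2([0,T]\times\T^d,\fh)$, we set
$$
Y_Q:=\sum_{y\in Q}Y^{(y)},\qquad Y'_Q:=\sum_{y\in Q}\sum_{j=1}^dy_j(\partial_jY)^{(y)},
$$
and we introduce the admissible triple and the function
\begin{align*}
\bC_Y&:=\big(i[h,Y_Q],\ i[h,Y_Q']+i[w,Y_Q],\ i[w,Y_Q']+i[v,Y_Q]\big),\\
\cG_Y(t,x,p,z)&:=\partial_pe\cdot i[Y,p]+\sum_{j=1}^d\partial_{z_j}e\cdot\big(i[Y,z_j]+i[\partial_jY,p]\big).
\end{align*}

\begin{lem}\label{lem:envelope}
If $F$ is the minimizer of Lemma \ref{lem:cell}, then at the point $(t,x,p,z)$,
$$
J^g(\partial_t\bH;F)=\partial_te\qquad\text{and}\qquad J^g(\bC_Y;F)=\cG_Y .
$$
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:module}.}
Suppose that $B\in\fL\cap\fA_\Lambda$ and $B^*\Omega=0$. If $A$ is the projection onto the configurations with no magnon in $\Lambda$, then $AB=0$, so that $\la\Omega,\xi(B)\ra=\la\Omega,\xi(AB)\ra=0$. Hence $B^*\Omega\mapsto\la\Omega,\xi(B)\ra$ is a well-defined antilinear form on $\cD$. Extending it to all finitely supported functions, we write it as $f\mapsto\la f,F\ra$, where $F$ is unique up to a symmetric function. For $A\in\fA$ and $B\in\fL$,
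$$
\la A\Omega,\xi(B)\ra=\la\Omega,\xi(A^*B)\ra=\la B^*A\Omega,F\ra=\la A\Omega,BF\ra,
$$
and so $\xi(B)=BF$. The covariance of $\xi$ now reads $B(U_{-y}F-F)=0$ for all $B\in\fL$. Therefore $F\in\cK$.\qed

\medskip

\noindent{\bf Proof of Lemma \ref{lem:slope}.}
The difference $F(\eta+\be_j)-F(\eta)$ is constant on each sector, where $\eta+\be_j$ denotes the translated configuration. In the one-magnon sectors these constants define $\zeta_j$, and the bonds $\{(0,1),(\be_j,1)\}$ give $|\zeta|\le\|F\|$. It remains to see that the constant is zero in a sector with $r\ge2$ magnons. Place the magnons on sites $(y,1)$ at mutual distances at least $R\ge3$. Then $\eta+\be_j$ is reached from $\eta$ by $r$ exchanges. After a translation, each of the $r$ increments of $F$ has the form $F(\tilde\eta^b)-F(\tilde\eta)$, with $b\in\cB_0$ and $\tilde\eta$ of diameter at least $R-1$. Since $\|F\|<\infty$, these increments tend to zero as $R\to\infty$.\qed

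\medskip

\noindent{\bf Proof of Lemma \ref{lem:dense}.}
Let $\cB$ be the set of all translates of the bonds of $\cB_0$, and let $[\eta]$ denote the class of $\eta$ modulo translations. For $F\in\cK_0$,
\begin{equation}\label{eq:quotient}
\|F\|^2=\frac12\sum_{[\eta]}\sum_{b\in\cB}|F(\eta^b)-F(\eta)|^2 .
\end{equation}
Different sectors are orthogonal, so we may assume that $F$ is supported in one sector $S$, with $r\geq1$ magnons. Constants may depend on $r$. Each $\eta\in S$ is modified by at most $C$ bonds.

If $r=1$, there are finitely many classes, and $F=\Gamma_f$ with $f\in\cD$ after subtraction of a constant. Let $r\ge2$, so that there are infinitely many classes. A function supported on finitely many classes lies in the closure of $\{\Gamma_f:f\in\cD\}$. Indeed we may cancel its sum by spreading the opposite mass evenly over $L$ other classes, and by \eqref{eq:quotient} this correction has squared norm $O(1/L)$. It is therefore enough to approximate $F$ weakly by functions supported on finitely many classes.

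Let $\Lambda_R=\{0,\dots,3R\}^d$, let $S_R$ be the set of $\eta\in S$ supported in $\Lambda_R$, and let $\bar F_R$ be the mean of $F$ on $S_R$. On a finite connected graph, the interchange process has the same spectral gap as the random walk \cite{CLR}. For the sites and bonds of $\Lambda_R$ this gap is at least $cR^{-2}$. Functions on $S_R$ lift to functions of permutations, and so
$$
\sum_{\eta\in S_R}|F(\eta)-\bar F_R|^2\le CR^2\sum_{b\subset\Lambda_R}\sum_{\eta\in S_R}|F(\eta^b)-F(\eta)|^2\le CR^{d+2}\|F\|^2 .
$$
Let $\diam\eta$ be the $\ell^\infty$ diameter of the set of occupied cells. A class of diameter at most $R$ has at least $R^d$ representatives in $S_R$, whence
\begin{equation}\label{eq:poincare}
\sum_{[\eta]\subset S,\ \diam\eta\le R}|F(\eta)-\bar F_R|^2\le CR^2\|F\|^2 .
\end{equation}
Set $\phi_R(\eta)=(1-\diam\eta/R)_+$ and $F_R=\phi_R\,(F-\bar F_R)$ on $S$. Then
$$
F_R(\eta^b)-F_R(\eta)=\phi_R(\eta^b)\big(F(\eta^b)-F(\eta)\big)+\big(\phi_R(\eta^b)-\phi_R(\eta)\big)\big(F(\eta)-\bar F_R\big).
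$$
The increment of $\phi_R$ is at most $1/R$, and it vanishes if $\diam\eta>R$. By \eqref{eq:poincare}, $\|F_R\|\le C\|F\|$. Next, two elements of $S_R$ are joined by at most $CR$ exchanges. Erasing the loops of the corresponding path of classes and using the Cauchy--Schwarz inequality in \eqref{eq:quotient}, we get $|F(\eta)-\bar F_R|\le C\sqrt R\,\|F\|$ whenever $\diam\eta\le R$. Thus the increments of $F_R$ converge pointwise to those of $F$, and $F_R\rightharpoonup F$ in $\cK$.\qed

\medskip

\noindent{\bf Proof of Lemma \ref{lem:cell}.}
We may truncate $Z$ in \eqref{eq:cell} to a large finite sum. Since $h^g\Omega=0$, the expectation in \eqref{eq:cell} is
$$
\la iZ^g\Omega,h^g\,iZ^g\Omega\ra+2\re\la w^g\Omega,iZ^g\Omega\ra+\la v\ra_p .
$$
We have $iX_j^g|0\ra=\zeta_j$ modulo $|0\ra$. Hence, up to a multiple of $\Omega$, $iZ^g\Omega$ is a truncation of $\ell_\zeta+\Gamma_f$ with $f=i(K^g-\la K\ra_p)\Omega$, and the expectation equals $J^g(\bH;\ell_\zeta+\Gamma_f)$. Every $f\in\cD$ is obtained in this way, with $K^g=i|\Omega\ra\la f|-i|f\ra\la\Omega|$ in a large cube. By Lemma \ref{lem:dense}, $e$ is the infimum of $J^g(\bH;\cdot)$ on $\ell_\zeta+\cK_0$.

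The form $h^g[\cdot,\cdot]$ is bounded and satisfies $h^g[F]\ge c_0\|F\|^2$. So there is a unique minimizer, characterized by $h^g[\Gamma_f,F]+\overline{\la w^g\Omega,\Gamma_f\ra}=0$ for all $f\in\cD$. This is \eqref{eq:EL}.

The space $\cK_0$ is fixed, and the quadratic and linear parts of $J^g(\bH;\cdot)$ depend smoothly on $(t,x,g)$ in norm. The minimum is therefore smooth in $(t,x,g,\zeta)$ and is a polynomial of degree two in $\zeta$. By Lemma \ref{lem:slope} its quadratic part is at least $c_0|\zeta|^2$. Using local smooth frames we obtain the same properties for $e$. For $p\in M$ and $z\in\fh^d$, with tangential and normal parts $z^\top$ and $z^\perp$, we extend $e$ as $e(t,x,p,z^\top)+|z^\perp|^2$. We then compose with the nearest point projection onto $M$, and interpolate with $|z|^2$ by a cutoff in $p$.\qed

\medskip

\noindent{\bf Proof of Lemma \ref{lem:envelope}.}
The smooth function $t'\mapsto J^g(\bH(t',x);F)-e(t',x,p,z)$ is nonnegative and vanishes at $t'=t$. This gives the first identity for $0<t<T$, and by continuity at the endpoints. For the second, let
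$$
g_\eps=\exp(i\eps Y)g,\qquad p_\eps=g_\eps|0\ra\la0|g_\eps^*,\qquad
z_{j,\eps}=\exp(i\eps Y)\big(z_j+\eps\,i[\partial_jY,p]\big)\exp(-i\eps Y).
$$
In the frame $g_\eps$, $z_\eps$ has slope $\zeta+\eps\zeta'$, where $\zeta'$ is the slope of $i[\nabla Y,p]$ in the frame $g$. Hence
$$
e(t,x,p_\eps,z_\eps)\le J^{g_\eps}(\bH;F+\eps\ell_{\zeta'}),
$$
with equality at $\eps=0$, and the two sides have the same derivative there. On the left it is $\cG_Y$. On the right, the variation of the frame replaces each $B\in\{h,w,v\}$ by $i[B,Y_Q]$. Since $(1-\Pi_Q)\ell_{\zeta'}=(1-\Pi_Q)\,i(Y_Q')^g\Omega$, the variation of $F$ contributes
$$
2\re h^g[\ell_{\zeta'},F]+2\re\la w^g\Omega,\ell_{\zeta'}\ra
=2\re\big\la(i[h,Y'_Q])^g\Omega,F\big\ra+\big\la i[w,Y_Q']\big\ra_p .
$$
The total is $J^g(\bC_Y;F)$.\qed

\section{The central step: a replacement formula}\label{sect:replace}

In this section and the next one, the $\omega_N$ are solutions of \eqref{eq:schro} for which we assume only that $\sup_NE_N(0)<\infty$. A \emph{field} is a continuous function from $[0,T]\times\T^d$ to some $\fA_\Lambda$. For a triple of fields $\bB$ which is admissible at each point, and for $N$ large, we set
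$$
\bB_N(t):=\frac1{N^d}\sum_x\big\la\tau_x(N^2B_2+NB_1+B_0)(t,\tfrac xN)\big\ra_{N,t}.
$$

\begin{prop}\label{prop:replace}
Each sequence $\bB_N$ is bounded in $L^\infty(0,T)$. Moreover, after extraction of a subsequence, there exist
\begin{itemize}
\item a measurable family $\nu_{t,x}$ of probability measures on $M$, for which we write $d\nu_t=d\nu_{t,x}(p)\,dx$ and $d\nu=d\nu_t\,dt$,
\item a function $z\in L^2(\nu)$ with $z(t,x,p)\in(T_pM)^d$,
\item a nonnegative function $\fd\in L^\infty(0,T)$,
\end{itemize}
with the following property. Let $g=g(p)$ be a fixed Borel choice of frames, and let $F$ be the minimizer of Lemma \ref{lem:cell} at $(t,x,p,z(t,x,p))$. For every admissible triple of fields with values in $\fA_\Lambda$,
\begin{equation}\label{eq:replace}
\bB_N\ \overset{*}{\rightharpoonup}\ \int J^g(\bB;F)\,d\nu_t+r_\bB(t)\quad\text{in }L^\infty(0,T),\qquad
|r_\bB|\le C_\Lambda\,\fd\,\sup\|B_2\| .
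\end{equation}
If $B_2=h$, then $r_\bB=\fd$.
\end{prop}

\begin{proof}
{\bf Step 1: Bounds.} Let $q=1-\Pi_\Lambda$. In any state,
\begin{equation}\label{eq:basic}
|\la B\ra|\le\|B\|\la q\ra^{1/2}\ \text{ if }B\in\fL\cap\fA_\Lambda,\qquad
|\la B\ra|\le\|B\|\la q\ra\ \text{ if }B\in\fQ\cap\fA_\Lambda .
\end{equation}
The middle term of an admissible triple splits as
\begin{equation}\label{eq:split}
B_1=\tilde B+\tilde B^*,\qquad \tilde B=(\Pi_\Lambda+\tfrac12q)B_1q\in\fL .
\end{equation}
Set $E_N^0(t)=N^{2-d}\sum_x\la\tau_xh^0\ra_{N,t}$. By \eqref{eq:gap}, \eqref{eq:basic} and \eqref{eq:split}, we have $|\bB_N|\le C(1+E_N^0)$ and $E_N\ge c_0E_N^0-C(1+E_N^0)^{1/2}$. Since $E_N'=(\partial_t\bH)_N$, Gronwall's inequality gives $\sup_{N,t}E_N^0(t)<\infty$. This proves the first claim, and also
\begin{equation}\label{eq:apriori}
N^{2-d}\sum_x\la\tau_xq\ra_{N,t}\le C_\Lambda .
\end{equation}

Consider the positive functionals on fields
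$$
\sm_N(B):=\int_0^T\frac1{N^d}\sum_x\big\la\tau_xB(t,\tfrac xN)\big\ra_{N,t}\,dt .
$$
By \eqref{eq:basic}, \eqref{eq:apriori} and a diagonal argument, along a subsequence the limits
$$
\sm^0(B)=\lim\sm_N(B),\qquad\sm^1(B)=\lim N\sm_N(B),\qquad\sm^2(B)=\lim N^2\sm_N(B)
$$
exist for all fields with values in $\fA$, $\fL$ and $\fQ$ respectively. For each $\Lambda$, the three sequences of functionals are bounded for the supremum norm. Since $\sm_N(\tau_yB)=\sm_N(B(\cdot,\cdot-y/N))$ and fields are uniformly continuous, the three limits are invariant under $\tau_y$.

\medskip

{\bf Step 2: Order one.} We have $|\sm^0(B)|\le\iint\|B\|\,dx\,dt$. Hence $\sm^0$ is the integral of a measurable family of states on $\fA$ indexed by $(t,x)$. By \eqref{eq:apriori}, almost all of them give the value $1$ to every $\Pi_\Lambda$, and so they are permutation invariant. By the quantum de Finetti theorem \cite{St,HM}, such a state is the mixture of the product states $\varrho^{\otimes}$ with respect to a unique probability measure on one-site density matrices $\varrho$. The expectation of $P_b$ is $1$ and equals the mean of $\tr\varrho^2$, so this measure $\nu_{t,x}$ is carried by $M$. The functions $p\mapsto\la A\ra_p$ are the polynomials on $M$, which are dense in $\mathcal C(M)$. In particular $\nu_{t,x}$ is measurable, and
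\begin{equation}\label{eq:m0}
\sm^0(B)=\int\la\Omega,B^g\Omega\ra\,d\nu .
\end{equation}

We claim that the functions $A^g\Omega$, with $A$ a field, are dense in $L^2(\nu,\ell^2)$. Let $\Psi$ be orthogonal to all of them. We test against the field $\varphi\,(\tau_aA')A$, with $\varphi(t,x)$ scalar and $A,A'\in\fA$, and let $|a|\to\infty$. By \eqref{eq:cluster} and dominated convergence,
$$
\int\varphi\,\la A'\ra_p\,\la\Psi,A^g\Omega\ra\,d\nu=0 .
$$
As $\varphi$ and $A'$ are arbitrary, $\la\Psi,A^g\Omega\ra=0$ almost everywhere. Since $\fA$ has countable dimension and $\fA\Omega$ is dense in $\ell^2$, we get $\Psi=0$.

\medskip

{\bf Step 3: Order $1/N$.} Let $A$ be a field and $B$ a field with values in $\fL$. The Cauchy--Schwarz inequality for $\sm_N$ and \eqref{eq:m0} yield
$$
|\sm^1(A^*B)|^2\le\|A^g\Omega\|_{L^2(\nu,\ell^2)}^2\ \sm^2(B^*B).
$$
By Step 2 there is a unique $\xi(B)\in L^2(\nu,\ell^2)$ such that
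\begin{equation}\label{eq:m1}
\sm^1(A^*B)=\int\la A^g\Omega,\xi(B)\ra\,d\nu\quad\text{for all }A,\qquad\|\xi(B)\|^2\le\sm^2(B^*B).
\end{equation}
By uniqueness and translation invariance, $\xi$ is linear, $\xi(AB)=A^g\xi(B)$ and $\xi(\tau_yB)=U_y\xi(B)$. Fix representatives of $\xi(B)$ for constant $B$ in a countable basis of $\fL$. Outside a single null set, these identities then hold at the point $s=(t,x,p)$ for all constant $A$ and $B$. Lemma \ref{lem:module}, applied to $B^g\mapsto\xi(B)(s)$, provides $F_s\in\cK$ with
\begin{equation}\label{eq:xi}
\xi(B)(s)=B^gF_s .
\end{equation}
Writing $B=B(1-\Pi_\Lambda)$, we extend \eqref{eq:xi} to all fields with values in $\fL$. By \eqref{eq:m1}, $\int\|F_s\|^2d\nu<\infty$. We define $z(s)$ as the element of $(T_pM)^d$ corresponding to the slope of $F_s$. It belongs to $L^2(\nu)$ by Lemma \ref{lem:slope}.

\medskip

{\bf Step 4: $F_s$ is the minimizer.} Set $\jmath_s=h^gF_s+w^g\Omega$, which defines an element of $L^2(\nu,\ell^2)$, and $L_s(f)=\sum_y\la U_yf,\jmath_s\ra$. We must show that $L_s=0$ on $\cD$ for almost every $s$.

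Let $G$ be a smooth field with values in $\fL$, compactly supported in $0<t<T$. Integrating in time the derivative of $N^{-d}\sum_x\la\tau_xG(t,x/N)\ra_{N,t}$, we obtain
$$
\sm_N\Big(\partial_tG+i\sum_y\big[\tau_y(N^2h+Nw+v)(\cdot,\cdot+\tfrac yN),\,G\big]\Big)=0,
$$
where the sum has boundedly many nonzero terms. Both $(\tau_yh)G$ and $G\,\tau_yh$ take values in $\fL$. We divide by $N$ and pass to the limit:
$$
\sum_y\Big(\sm^1\big([\tau_yh,G]\big)+\sm^0\big([\tau_yw,G]\big)\Big)=0 .
$$
Now $\sm^1((\tau_yh)G)=0$ by \eqref{eq:m1}, since $h^g\Omega=0$, and $\sm^0((\tau_yw)G)=0$ by \eqref{eq:m0}, since $G^g\Omega=0$. What remains is
\begin{equation}\label{eq:averaged}
\int L_s\big((G^*)^g\Omega\big)\,d\nu=0 .
\end{equation}

We next localize \eqref{eq:averaged} in $p$. Take $G=\varphi\,G_0\,\tau_aA$, where $\varphi(t,x)$ is a real test function, $G_0\in\fL\cap\fA_\Lambda$, $A\in\fA_\Lambda$, and $|a|$ is large. The two operators commute, so $G$ takes values in $\fL$. We have
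$$
L_s\big((G^*)^g\Omega\big)=\varphi\sum_y\big\la(\tau_yG_0^*)^g\,(\tau_{y+a}A^*)^g\,\Omega,\ \jmath_s\big\ra .
$$
By \eqref{eq:support}, only the terms with $y\in Q-\Lambda$ or $y+a\in Q-\Lambda$ contribute. Let $|a|\to\infty$ and use \eqref{eq:cluster}. The sum of the terms of the first kind tends to $\la A\ra_p\,L_s((G_0^*)^g\Omega)$. Those of the second kind tend to zero, because $\la G_0\ra_p=0$. All terms are bounded by $C\|\jmath_s\|$, and therefore
$$
\int\varphi\,\la A\ra_p\,L_s\big((G_0^*)^g\Omega\big)\,d\nu=0 .
$$
As in Step 2, it follows that for almost every $s$, $L_s$ vanishes on $\fL^*\Omega=\cD$. By Lemma \ref{lem:cell}, $F_s$ is the minimizer at $(t,x,p,z(s))$.

\medskip

{\bf Step 5: Order $1/N^2$.} For a field $B$ with values in $\fQ$, let
$$
\mathsf r(B):=\sm^2(B)-\int B^g[F_s]\,d\nu .
$$
If $B\ge0$, then $B^{1/2}$ is again a field with values in $\fQ$. Applying \eqref{eq:xi} and the inequality in \eqref{eq:m1} to $B^{1/2}$, we get $\mathsf r(B)\ge0$. Thus $\mathsf r$ is a positive functional, and it is invariant under the $\tau_y$.

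Let $\varphi(t)\ge0$ be continuous. By Step 1, $0\le\mathsf r(\varphi h)\le C\int\varphi\,dt$, so that $\mathsf r(\varphi h)=\int\varphi\,\fd\,dt$ for some nonnegative $\fd\in L^\infty(0,T)$. By \eqref{eq:gap} and \eqref{eq:hyp},
$$
\pm B_2\le C_\Lambda\sup\|B_2\|\sum_{y\in\Lambda}\tau_yh .
$$
Hence $\mathsf r(\varphi B_2)=\int\varphi\,r_\bB\,dt$, with $r_\bB$ as in \eqref{eq:replace}. Finally, by \eqref{eq:split}, \eqref{eq:m1} and \eqref{eq:xi},
$$
N\sm_N(\varphi B_1)\longrightarrow2\re\int\varphi\,\la\Omega,\tilde B^gF_s\ra\,d\nu=2\re\int\varphi\,\la B_1^g\Omega,F_s\ra\,d\nu .
$$
Adding $\sm^2(\varphi B_2)$ and $\sm^0(\varphi B_0)$, we obtain \eqref{eq:replace}.
\end{proof}

\section{Integral identities for the limit}\label{sect:weak}

For $Y\in\mathcal C^2([0,T]\times\T^d,\fh)$, let
$$
I_N^Y(t):=\frac1{kN^d}\sum_x\big\la Y(t,\tfrac xN)^{(x)}\big\ra_{N,t}.
$$
In integrals against $\nu_t$, functions of $(t,x,p,z)$ are evaluated at $z=z(t,x,p)$.

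\begin{prop}\label{prop:weak}
Along the subsequence of Proposition \ref{prop:replace}, $E_N$ and $I_N^Y$ converge uniformly on $[0,T]$ to Lipschitz functions $\cE$ and $I^Y$. For almost every $t$,
\begin{gather}
\int\big(p\cdot\partial_jX+z_j\cdot X\big)\,d\nu_t=0\qquad\forall X\in\mathcal C^1(\T^d,\fh),\ 1\le j\le d,\label{eq:grad}\\
\cE(t)=\int e\,d\nu_t+\fd(t),\qquad\Big|\cE'(t)-\int\partial_te\,d\nu_t\Big|\le C\,\fd(t),\label{eq:energy}
\end{gather}
and $I^Y(t)=\int Y\cdot p\,d\nu_t$, with
\begin{equation}\label{eq:motion}
\Big|\frac{d}{dt}I^Y(t)-\int\Big(\partial_tY\cdot p+\frac1k\cG_Y\Big)d\nu_t\Big|\le C\,\fd(t)\,\sup\big\|[h,Y_Q]\big\| .
\end{equation}
\end{prop}

\begin{proof}
For \eqref{eq:grad}, let $B_1(x)$ be $X(x)$ acting at the site $(\be_j,1)$ minus $X(x)$ acting at $(0,1)$. The triple $\bB=(0,B_1,0)$ is admissible. Summing by parts and using \eqref{eq:m0}, we see that $\bB_N\overset*\rightharpoonup-\int p\cdot\partial_jX\,d\nu_t$. On the other hand, $J^g(\bB;F)=2\re\la0|X^g|\zeta_j\ra=X\cdot z_j$. We apply \eqref{eq:replace} to a countable dense set of functions $X$.

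Since $E_N=\bH_N$ and $E_N'=(\partial_t\bH)_N$, the functions $E_N$ are uniformly Lipschitz and converge weakly, hence uniformly. Then \eqref{eq:energy} follows from \eqref{eq:replace} and Lemmas \ref{lem:cell} and \ref{lem:envelope}.

Finally, by \eqref{eq:schro},
$$
k\Big(\frac d{dt}I_N^Y-I_N^{\partial_tY}\Big)=\frac1{N^d}\sum_x\Big\la\tau_x\,i\Big[(N^2h+Nw+v)(t,\tfrac xN),\ \sum_{y\in Q}Y(t,\tfrac{x+y}N)^{(y)}\Big]\Big\ra_{N,t}.
$$
The inner sum equals $Y_Q+N^{-1}Y_Q'+N^{-2}Y''$, where $Y''\in\fA_Q$ is uniformly bounded. By \eqref{eq:basic} and \eqref{eq:apriori}, the contribution of $[h,Y'']$ is $O(1/N)$. Hence the right-hand side is $(\bC_Y)_N+O(1/N)$. We conclude again by \eqref{eq:replace} and Lemma \ref{lem:envelope}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:th1}

We may assume that the right-hand side of \eqref{eq:main} is finite. Every subsequence then has a further subsequence to which Propositions \ref{prop:replace} and \ref{prop:weak} apply, and it is enough to argue along the latter. For a map $\tilde u:\T^d\to\fh$, we write
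$$
W(t,\tilde u):=\partial_pe(t,x,\tilde u,\nabla\tilde u)-\dv\partial_ze(t,x,\tilde u,\nabla\tilde u),\qquad
V(t,\tilde u):=-\frac ik\,[W(t,\tilde u),\tilde u],
$$
so that \eqref{eq:limit} reads $\partial_tu=V(t,u)$.

\medskip

\noindent{\bf Step 1: A Taylor formula.} Let $\Phi(t,x,p,z)$ be a polynomial of degree two in $z$, with coefficients which are smooth in $p$, uniformly in $(t,x)$. We omit $(t,x)$ from the notation. Expanding first in $z$ and then in $p$, we find for $p\in M$ that
\begin{equation}\label{eq:taylor}
\begin{split}
\Phi(p,z)={}&\Phi(u,\nabla u)+\partial_p\Phi(u,\nabla u)\cdot(p-u)+\partial_z\Phi(u,\nabla u)\cdot(z-\nabla u)\\
&+\tfrac12\partial_z^2\Phi(p)(z-\nabla u,z-\nabla u)+O\big(|p-u|^2+|p-u|\,|z-\nabla u|\big).
\end{split}
\end{equation}
Suppose that $\partial_z\Phi(u,\nabla u)$ is $\mathcal C^1$ in $x$. By \eqref{eq:grad}, the integral of the two linear terms against $\nu_t$ is then
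\begin{equation}\label{eq:linear}
\int\Theta_\Phi\cdot(p-u)\,d\nu_t,\qquad\Theta_\Phi:=\partial_p\Phi(u,\nabla u)-\dv\partial_z\Phi(u,\nabla u).
\end{equation}

\medskip

\noindent{\bf Step 2: The relative energy.} For a constant $\lambda$ to be chosen, let $Y:=W(t,u)+2\lambda u$, which is of class $\mathcal C^2$, and define the Lipschitz function
$$
\cR(t):=\cE(t)-E(t,u(t))-I^Y(t)+\int_{\T^d}Y\cdot u\,dx .
$$
For $p\in M$ we have $|p-u|^2=-2u\cdot(p-u)$. By Proposition \ref{prop:weak}, for almost every $t$,
$$
\cR(t)=\fd(t)+\int\Big(e(p,z)-e(u,\nabla u)-W(t,u)\cdot(p-u)+\lambda|p-u|^2\Big)d\nu_t .
$$
We apply Step 1 to $\Phi=e$, for which $\Theta_\Phi=W(t,u)$. Since $e$ is uniformly convex in $z$, we may fix $\lambda$ so large that
\begin{equation}\label{eq:coercive}
\cR(t)\ge\fd(t)+c\int\big(|p-u|^2+|z-\nabla u|^2\big)\,d\nu_t .
\end{equation}

\medskip

\noindent{\bf Step 3: The Gronwall inequality.} For any $\mathcal C^2$ map $\tilde u$, an integration by parts gives
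\begin{equation}\label{eq:G}
\frac1k\int\cG_Y(\tilde u,\nabla\tilde u)\,dx=\frac1k\int W(t,\tilde u)\cdot i[Y,\tilde u]\,dx=\int Y\cdot V(t,\tilde u)\,dx .
\end{equation}
By cyclicity of the trace, we also have the pointwise identities
\begin{equation}\label{eq:ortho}
W(t,\tilde u)\cdot V(t,\tilde u)=\tilde u\cdot V(t,\tilde u)=0 .
\end{equation}
In particular $\frac d{dt}E(t,u(t))=\int\partial_te(u,\nabla u)\,dx$. Combining this with \eqref{eq:energy}, \eqref{eq:motion} and \eqref{eq:G}, we obtain
\begin{equation}\label{eq:Rprime}
\cR'(t)\le C\fd(t)+\int\big(\Phi(p,z)-\Phi(u,\nabla u)\big)\,d\nu_t,\qquad
\Phi:=\partial_te-\partial_tY\cdot p-\frac1k\cG_Y .
\end{equation}

We claim that $\Theta_\Phi$ is normal to $M$ at $u$. Fix $t$ and a smooth $X:\T^d\to\fh$. Let $u_\eps=\exp(i\eps X)\,u\,\exp(-i\eps X)$ and $\phi=i[X,u]$. By \eqref{eq:G} and \eqref{eq:ortho},
$$
\int\Phi(u_\eps,\nabla u_\eps)=(\partial_tE)(t,u_\eps)-\int\partial_tY\cdot u_\eps+\int\big(W(t,u_\eps)+2\lambda u_\eps-Y\big)\cdot V(t,u_\eps).
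$$
The bracket in the last integral vanishes at $\eps=0$. Let $\mathcal L$ be the linearization at $u$ of $\tilde u\mapsto W(t,\tilde u)+2\lambda\tilde u$. Differentiating at $\eps=0$, we get
$$
\int\Theta_\Phi\cdot\phi=\int(\partial_tW)(t,u)\cdot\phi-\int\partial_tY\cdot\phi+\int\mathcal L\phi\cdot\partial_tu,
$$
where $\partial_tW$ refers to the explicit dependence on time. The operator $\mathcal L$ is the Hessian of $E(t,\tilde u)+\lambda\int|\tilde u|^2$, so it is symmetric. As $\partial_tY=(\partial_tW)(t,u)+\mathcal L\,\partial_tu$, the right-hand side is zero. Since $X$ is arbitrary, the claim follows.

Because $M$ is a compact smooth submanifold, the claim implies $|\Theta_\Phi\cdot(p-u)|\le C|p-u|^2$ for all $p\in M$. We insert \eqref{eq:taylor} and \eqref{eq:linear} in \eqref{eq:Rprime} and use \eqref{eq:coercive}. This gives $\cR'\le C\cR$ almost everywhere, and so
\begin{equation}\label{eq:gronwall}
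\cR(t)\le\exp(Ct)\,\cR(0).
\end{equation}

\medskip

\noindent{\bf Step 4: Conclusion.} A one-site density matrix $\varrho$ satisfies $|\varrho-u|^2\le2(1-u\cdot\varrho)$. Hence $|I_N^Y(0)-\int Y(0)\cdot u(0)|\le C\delta_N(0)^{1/2}+o(1)$, and $\cR(0)$ is bounded by the right-hand side of \eqref{eq:main}. On the other hand, $\delta_N=1-I_N^u$ converges uniformly to a continuous function, equal almost everywhere to $\frac12\int|p-u|^2d\nu_t$. Thus \eqref{eq:main} follows from \eqref{eq:coercive} and \eqref{eq:gronwall}.

For well-prepared data we get $\cR\equiv0$ and $p=u$ almost everywhere for $\nu$. The definition of $\cR$ then shows that $\cE(t)=E(t,u(t))$. Finally, let $B\in\fA_\Lambda$ and let $A_x$ be the tensor product of the projections $u(t,y/N)$ over the sites of the cells $y\in x+\Lambda$. Then
$$
\big|\la\tau_xB\ra_{N,t}-\la B\ra_{u(t,x/N)}\big|\le C\la1-A_x\ra_{N,t}^{1/2}+\frac CN,\qquad
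1-A_x\le\sum_{y\in x+\Lambda}\big(1-u(t,\tfrac yN)\big)^{(y)} .
$$
Averaging over $x$, we bound the left-hand side of \eqref{eq:local} by $C(\delta_N(t)^{1/2}+N^{-1})$.\qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sect:th2}

\noindent{\bf Proof of i).} We apply Proposition \ref{prop:weak}. Since $\delta_N\to0$, $\nu_{t,x}$ is the Dirac mass at $u(t,x)$, and \eqref{eq:grad} gives $z=\nabla u$. Take $Y=\varphi(x)|1\ra\la1|$ with $\varphi$ smooth. The operator $h$ conserves the number of particles, so $[h,Y_Q]=0$ and \eqref{eq:motion} is an identity, whatever the value of $\fd$. Conjugation by $\exp(i\eps Y)$ changes $\theta$ into $\theta+\eps\varphi$. By \eqref{eq:gasenergy}, we therefore get
$$
\frac d{dt}\int\varphi\rho\,dx=\int\cG_Y(u,\nabla u)\,dx=2\int\chi\,\nabla\varphi\cdot D(\rho)\nabla\theta\,dx .
$$
This is the first equation of \eqref{eq:EK}. A solution of the mean-field system satisfies the same equation with $D^0$, and the last assertion follows by subtraction. Product states with a smooth profile have bounded energy, by the case $K=0$ of the computation in Appendix \ref{sect:prepared}.

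\medskip

\noindent{\bf Proof of ii).} We construct small periodic travelling waves of \eqref{eq:EK} and then shrink their wavelength. Set $a_1=\chi D_{11}$ and $a_2=D_{11}/(4\chi)$, and denote by $\dot a_1,\dot a_2$ their derivatives with respect to $\rho$. We look for a solution of the form
$$
\rho=r(x_1-t),\qquad\theta=\vartheta(x_1-t)-\mu t .
$$
The first equation of \eqref{eq:EK} holds if $\vartheta'=(r-\rho_0)/(2a_1(r))$. The second one becomes
\begin{equation}\label{eq:ode}
(2a_2r')'-\dot a_2r'^2=\dot a_1\vartheta'^2-\vartheta'-\mu .
\end{equation}
This is the equation of motion for the Lagrangian $a_2(r)r'^2-U_\mu(r)$, with
$$
U_\mu(r)=\frac{(r-\rho_0)^2}{4a_1(r)}+\mu r .
$$
For small $\mu$, $U_\mu$ has a nondegenerate minimum at $\rho_\mu=\rho_0-2a_1(\rho_0)\mu+O(\mu^2)$. For small $\eps>0$, the solution with $r(0)=\rho_\mu+\eps$ and $r'(0)=0$ is periodic and stays within $2\eps$ of $\rho_\mu$. Its period depends continuously on $\mu$ and remains bounded as $(\mu,\eps)\to0$.

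Take $\mu=\pm C_1\eps$ with $C_1$ large. The orbit then lies on one side of $\rho_0$, and the mean of $\vartheta'$ has sign $\mp$. By continuity, there is $\mu=\mu_\eps=O(\eps)$ for which this mean is zero. With $\vartheta(0)=0$, both $r$ and $\vartheta$ are then periodic, with a period $L_\eps$, and $|r-\rho_0|+|r'|+|\vartheta|=O(\eps)$.

Denote means over a period by a bar, and let $\beta_\eps=\overline{a_1\vartheta'^2+a_2r'^2}$, so that $0<\beta_\eps\le C\eps^2$. The mean of \eqref{eq:ode} gives
$$
\mu_\eps=\overline{\dot a_1\vartheta'^2+\dot a_2r'^2}=O(\beta_\eps).
$$
Multiplying \eqref{eq:ode} by $r-\rho_0=2a_1\vartheta'$ before taking the mean gives
$$
\overline{a_2r'^2}-\overline{a_1\vartheta'^2}=O(\eps\beta_\eps).
$$
Since $a_1a_2=D_{11}^2/4$, we conclude that
$$
\frac{\mu_\eps}{\beta_\eps}\longrightarrow\frac12\Big(\frac{\dot a_1}{a_1}+\frac{\dot a_2}{a_2}\Big)(\rho_0)=\frac{D_{11}'(\rho_0)}{D_{11}(\rho_0)} .
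$$

Choose an integer multiple $q_\eps$ of $L_\eps$ such that $q_\eps^2\beta_\eps\to\beta$. As $v=0$, \eqref{eq:EK} is invariant under parabolic scaling. Hence
$$
u_\eps(t,x):=p\big(r(q_\eps x_1-q_\eps^2t),\ \vartheta(q_\eps x_1-q_\eps^2t)-\mu_\eps q_\eps^2t\big)
$$
is a smooth solution of \eqref{eq:limit} on $[0,T]\times\T^d$, with energy $q_\eps^2\beta_\eps$. It converges uniformly to $u^*$. For each $\eps$, Proposition \ref{prop:prepared} and Theorem \ref{thm:main} provide solutions of \eqref{eq:schro} which converge to $u_\eps$, together with their energies, as $N\to\infty$. It remains to let $\eps=\eps(N)$ tend to zero slowly enough.\qed

\appendix

\section{On well-prepared initial data}\label{sect:prepared}

\begin{prop}\label{prop:prepared}
For every $u_0\in\mathcal C^2(\T^d,M)$ there are pure states $\omega_N(0)$ such that $\delta_N(0)\to0$, relative to $u_0$, and $\limsup_NE_N(0)\le E(0,u_0)$.
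\end{prop}

\begin{proof}
Fix $\eps>0$. Consider the expectation in \eqref{eq:cell} at $(0,x,u_0(x),\nabla u_0(x))$, with $X_j=i[u_0,\partial_ju_0]$. It is continuous in $x$, and it is convex in $K$ by the proof of Lemma \ref{lem:cell}. Since $e$ is continuous, a partition of unity yields a smooth self-adjoint $K:\T^d\to\fA_\Lambda$ for which this expectation is at most $e+\eps$ at every $x$. Let $\psi_x$ be a unit vector in the range of $u_0(x/N)$, and take the state
$$
\Psi_N=\exp(iS/N)\bigotimes_x\psi_x^{\otimes k},\qquad S=\sum_x\tau_xK(x/N).
$$

For $B\in\fA_Q$, Taylor's formula gives
$$
\exp(-iS/N)\,\tau_xB\,\exp(iS/N)=\tau_xB+\frac iN[\tau_xB,S]-\frac1{2N^2}[[\tau_xB,S],S]+O(N^{-3}),
$$
because the triple commutator has boundedly many terms. Up to an error $O(N^{-3})$, we may thus compute the expectation of $\tau_xB$ after restricting $S$ and the product vector to a large fixed cube around $x$. Translate $x$ to the origin and use a frame $g$ at $p=u_0(x/N)$. Up to a phase, the restricted state is then
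$$
\Omega+N^{-1}\tilde F+O(N^{-2}).
$$
Here $\tilde F$ is a truncation of $\ell_\zeta+\Gamma_f$, $\zeta$ is the slope of $\nabla u_0(x/N)$, and $f=i(K^g-\la K\ra_p)\Omega$ with $K=K(x/N)$. In particular $\delta_N(0)\to0$. Since $h^g\Omega=0$ and $\la\Omega,w^g\Omega\ra=0$, the expectation of $\tau_x(N^2h+Nw+v)$ equals $J^g(\bH;\ell_\zeta+\Gamma_f)+O(1/N)$, uniformly in $x$. Therefore $\limsup_NE_N(0)\le E(0,u_0)+\eps$, and a diagonal argument completes the proof.
\end{proof}

If $k=1$, $h=h^0$ and $w=0$, then $\ell_\zeta$ is orthogonal to $\cK_0$. So $K=0$ is optimal and $\Psi_N$ is a product state, as stated in Remark \ref{rem:data}.

\section{On the cell problem for the two examples}\label{sect:examples}

\noindent{\bf The lattice gas.} Let $\psi=\sqrt{1-\rho}\,|0\ra+\sqrt\rho\,\exp(i\theta)|1\ra$ with $0<\rho<1$, and let $\psi^\otimes$ be its tensor power over a large cube. Both components of $\psi$ are nonzero. Hence $iK\psi^\otimes=f(\eta)\psi^\otimes$ for a complex local function $f$, and every $f$ arises in this way up to an additive constant. Modulo $\psi$,
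$$
iX_j\psi=\partial_j\psi=a_j\eta\,\psi,\qquad a=\frac{\nabla\rho}{2\chi}+i\nabla\theta .
$$
For any function $\varphi(\eta)$,
$$
\la\varphi\psi^\otimes,h\,\varphi\psi^\otimes\ra=\frac12\sum_j\mathbb E_\rho\big[c_j|\nabla_j\varphi|^2\big].
$$
We apply this to $\varphi=\sum_y((a\cdot y)\eta_y+\tau_yf)$. The real and imaginary parts decouple, and \eqref{eq:cell} and \eqref{eq:GK} give \eqref{eq:gasenergy}. In the coordinates $(\rho,\theta)$, the equation $i\partial_tu=[W,u]$ reads $\partial_t\rho=W\cdot\partial_\theta p$, $\partial_t\theta=-W\cdot\partial_\rho p$. This is \eqref{eq:EK}.

For $d=1$ and $c_1=1+\eta_{-1}\eta_2$, take $a=1$ and $f=(\eta_{-1}-\rho)(\eta_1-\rho)(\eta_2-\rho)$. The derivative at $0$, in the direction $f$, of the functional in \eqref{eq:GK} is a nonzero multiple of
$$
\sum_y\mathbb E_\rho\big[c_1(\eta_1-\eta_0)\,\tau_yf\big]=\chi^3,
$$
where we used that $\{-1,0,2\}$ is not a translate of $\{-1,1,2\}$. Hence $D<D^0$.

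\medskip

\noindent{\bf The compass ferromagnet.} In a frame $g$ at $p=\frac12(1+m\cdot\sigma)$, we have $(\sigma^j)^g|0\ra=m_j|0\ra+\alpha_j|1\ra$, where $(\re\alpha,\mathrm{Im}\,\alpha,m)$ is an orthonormal basis of $\R^3$. Thus
$$
\sum_jm_j\alpha_j=\sum_j\alpha_j^2=0,\qquad|\alpha_j|^2=1-m_j^2 .
$$
We identify a configuration with its support, and write $\mathbf 1_A$ for the indicator of the configuration $A$. Then
$$
w^g\Omega=\kappa\sum_j\Big(m_j\alpha_j\big(\mathbf 1_{\{0\}}+\mathbf 1_{\{\be_j\}}\big)+\alpha_j^2\,\mathbf 1_{\{0,\be_j\}}\Big).
$$
As $h=h^0$, the sectors decouple. The one-magnon sector contributes $\frac14|\nabla m|^2+\kappa\sum_jm_j\partial_jm_j$, and the second term has zero integral.

In the two-magnon sector, $F(\{x,y\})=\varphi(y-x)$ with $\varphi$ even on $\Z^3\setminus\{0\}$. We have to minimize
$$
\sum_{\{y,y'\}}|\varphi(y)-\varphi(y')|^2+2\re\la s,\varphi\ra,
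$$
where the sum runs over the edges of $\Z^3\setminus\{0\}$, $s(\pm\be_j)=\kappa\alpha_j^2/2$, and $s=0$ elsewhere. Since $\sum_j\alpha_j^2=0$, the function $\varphi_1=G*s$ vanishes at $0$ and equals $\gamma s$ on the six neighbours of $0$. The positive graph Laplacian of $\Z^3\setminus\{0\}$ therefore maps $\varphi_1$ to $(1-\gamma)s$. The energy of $\varphi_1$ on this graph is $\gamma(1-\gamma)\|s\|^2$, which shows that $0<\gamma<1$. By Lemma \ref{lem:cell} the minimizer is $-\varphi_1/(1-\gamma)$, and the minimum is $-\gamma\|s\|^2/(1-\gamma)$. As $\|s\|^2=\frac{\kappa^2}2(1+\sum_jm_j^4)$, we obtain
$$
E=\int_{\T^3}\Big(\frac14|\nabla m|^2-\frac{\kappa^2\gamma}{2(1-\gamma)}\Big(1+\sum_jm_j^4\Big)\Big)dx .
$$
In terms of $m$, \eqref{eq:limit} reads $\partial_tm=-2m\times\delta E/\delta m$, which is \eqref{eq:compass}.

\begin{thebibliography}{99}

\bibitem{Al} G. Allaire, \emph{Homogenization and two-scale convergence}, SIAM J. Math. Anal. 23 (1992), 1482--1518.

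\bibitem{Be} C. Bernardin, \emph{Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures}, Stochastic Process. Appl. 101 (2002), 43--68.

\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi, \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011), 351--361.

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. 23 (2010), 831--851.

\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{DGMSV} B. Doyon, S. Gopalakrishnan, F. M{\o}ller, J. Schmiedmayer and R. Vasseur, \emph{Generalized hydrodynamics: a perspective}, arXiv:2311.03438.

\bibitem{FI} R. Feola and F. Iandoli, \emph{Local well-posedness for the quasi-linear Hamiltonian Schr\"odinger equation on tori}, J. Math. Pures Appl. 157 (2022), 243--281.

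\bibitem{FKL} J. Fr\"ohlich, A. Knowles and E. Lenzmann, \emph{Semi-classical dynamics in quantum spin systems}, Lett. Math. Phys. 82 (2007), 275--296.

\bibitem{FGW} T. Funaki, C. Gu and H. Wang, \emph{Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process}, arXiv:2404.12234.

\bibitem{FUY} T. Funaki, K. Uchiyama and H.-T. Yau, \emph{Hydrodynamic limit for lattice gas reversible under Bernoulli measures}, in Nonlinear Stochastic PDEs, IMA Vol. Math. Appl. 77, Springer, 1996, 1--40.

\bibitem{GLT} J. Giesselmann, C. Lattanzio and A. E. Tzavaras, \emph{Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics}, Arch. Ration. Mech. Anal. 223 (2017), 1427--1484.

\bibitem{He} C. L. Henley, \emph{From classical to quantum dynamics at Rokhsar--Kivelson points}, J. Phys.: Condens. Matter 16 (2004), S891.

\bibitem{HM} R. L. Hudson and G. R. Moody, \emph{Locally normal symmetric states and an analogue of de Finetti's theorem}, Z. Wahrsch. Verw. Gebiete 33 (1976), 343--351.

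\bibitem{JS} R. L. Jerrard and D. Smets, \emph{On Schr\"odinger maps from $T^1$ to $S^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 637--680.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.

\bibitem{KNPP} M. Kwa\'snicki, M. Napi\'orkowski, S. Petrat and M. Pietruszka, \emph{Dynamics of low energy wave packets in the one-dimensional quantum Heisenberg ferromagnet}, arXiv:2610.17883.

\bibitem{MOS} A. J. McRoberts, V. Oganesyan and A. Scardicchio, \emph{Exact results on the hydrodynamics of certain kinetically-constrained hopping processes}, arXiv:2507.17806.

\bibitem{MPS} M. Moser, A. Prets and W. L. Spitzer, \emph{Time evolution of spin waves}, Phys. Rev. Lett. 83 (1999), 3542.

\bibitem{NY} B. Nachtergaele and H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. 243 (2003), 485--540.

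\bibitem{Qu} J. Quastel, \emph{Diffusion of color in the simple exclusion process}, Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{RMM} J. G. Rau, P. A. McClarty and R. Moessner, \emph{Pseudo-Goldstone gaps and order-by-quantum-disorder in frustrated magnets}, Phys. Rev. Lett. 121 (2018), 237201.

\bibitem{RWF} J. Ren, Y.-P. Wang and C. Fang, \emph{Quasi-Nambu-Goldstone modes in many-body scar models}, arXiv:2405.00785.

\bibitem{RK} D. S. Rokhsar and S. A. Kivelson, \emph{Superconductivity and the quantum hard-core dimer gas}, Phys. Rev. Lett. 61 (1988), 2376.

\bibitem{St} E. St{\o}rmer, \emph{Symmetric states of infinite tensor products of $C^*$-algebras}, J. Funct. Anal. 3 (1969), 48--68.

\bibitem{VV} J. H. Van Vleck, \emph{On the anisotropy of cubic ferromagnetic crystals}, Phys. Rev. 52 (1937), 1178.

\bibitem{Va} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. 283, 1993, 75--128.

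\end{thebibliography}

\end{document}
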